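\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\OptPlans}{OptPlans}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Leb}{\mathscr{L}}
\newcommand{\Haus}{\mathscr{H}}
\newcommand{\Prob}{\mathscr{P}}
\newcommand{\de}{\,\mathrm d}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title{\textbf{On the existence of $L^p$-Optimal Transport maps\\ for metrics of low regularity}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how regular a Riemannian metric must be for the Monge problem with cost $d^p$ to be solvable whenever the first marginal is absolutely continuous. Let $p\in(1,\infty)$. In dimension two no smoothness is needed: in \emph{locally planar} geodesic spaces, optimal maps exist and are dense among optimal plans, with no curvature or non-branching assumption. This covers continuous Riemannian and Finsler surfaces, polyhedral surfaces and planar domains with obstacles. In dimension at least three, existence holds for all complete metrics of class $C^{1,\omega}$ if and only if $\int_0^1 (r\omega(r))^{-1/2}\de r=\infty$. In particular, McCann's theorem fails for a metric which is $C^{1,\alpha}$ for every $\alpha<1$. For $p=1$, existence fails in every class $C^{1,\omega}$ larger than $C^{1,1}$, already on surfaces.
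\end{abstract}

\section{Introduction}

Let $(X,d)$ be a complete and separable metric space, let $p\in[1,\infty)$ and set $c(x,y)=d(x,y)^p$. For two Borel probability measures $\mu,\nu\in\Prob(X)$, the $L^p$-optimal transport problem in Monge's form is
\begin{equation}\label{eq:M}
\inf\left\{\int_X c(x,T(x))\de\mu(x) : T:X\to X \text{ Borel},\ T_\#\mu=\nu\right\}, \tag{M}
\end{equation}
and its minimisers are the optimal transport maps. Kantorovich's relaxation replaces maps with the set $\mathsf{Adm}(\mu,\nu)$ of probability measures on $X\times X$ with marginals $\mu$ and $\nu$:
\begin{equation}\label{eq:K}
\mathscr C(\mu,\nu):=\inf\left\{\int_{X\times X}c\de\pi : \pi\in\mathsf{Adm}(\mu,\nu)\right\}. \tag{K}
\end{equation}
When $\mathscr C(\mu,\nu)<\infty$, the minimisers of \eqref{eq:K} form a non-empty convex set $\OptPlans(\mu,\nu)$, which is compact and metrisable in the weak topology. If one of them is induced by a map, that is, has the form $(\id,T)_\#\mu$, then $T$ solves \eqref{eq:M}.

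For $p=2$ and $\mu$ absolutely continuous, the optimal plan is unique and induced by a map in Euclidean space, by Brenier \cite{Brenier}, and on Riemannian manifolds with a $C^2$ metric, by McCann \cite{McCann}. Existence on such manifolds for $p=1$ is due to Feldman and McCann \cite{FM}. The extensions to nonsmooth spaces rest on a lower curvature bound or a measure contraction inequality, usually together with some form of non-branching, see \cite{Bertrand,GRS,CH,CM,Schultz} and, for $p=1$, \cite{CavMonge}. Other results allow branching but concern distances with explicit geodesics. We mention \cite{CDS} for norms in the plane, \cite{BB} for convex costs in $\R^N$, \cite{CJ} for the distance around a convex obstacle, and the work of Liu, Magnabosco and Xia \cite{LMX} on cylinder-like norms, which is our starting point.

These theorems leave out Riemannian metrics of low regularity, which arise for instance when synthetic and distributional curvature bounds are compared \cite{KOV}. McCann's argument needs geodesics to be determined by their initial velocity. This is true for $C^{1,1}$ metrics, but minimising geodesics of a $C^{1,\alpha}$ metric can branch, as in the examples of Hartman and Wintner \cite{HW} (see also \cite{SS}). Branching alone does not rule out optimal maps, as normed spaces show. To our knowledge, it was open whether optimal maps exist for continuous, Lipschitz or $C^{1,\alpha}$ metrics, even on surfaces. We answer this question in every dimension $N\geq2$. Below, $\omega$ is a modulus of continuity for the first derivatives of the metric.
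\begin{itemize}
\item If $p>1$ and $N=2$, optimal maps exist for every complete length distance that is locally bi-Lipschitz to the Euclidean one. Moreover, they are dense in $\OptPlans(\mu,\nu)$ (Theorem \ref{thm:main} and Corollary \ref{cor:surfaces}).
\item If $p>1$ and $N\geq3$, they exist for every complete $C^{1,\omega}$ metric if and only if
\begin{equation}\label{eq:O}
\int_0^1\frac{\mathrm d r}{\sqrt{r\,\omega(r)}}=\infty \tag{O}
\end{equation}
(Theorems \ref{thm:osgood} and \ref{thm:counter}). In the counterexample both marginals have bounded density.
\item If $p=1$ and $N\geq2$, they can fail to exist as soon as $\omega(r)/r\to\infty$ for $r\to0$ (Theorem \ref{thm:L1}).
\end{itemize}

Our strategy on surfaces comes from \cite{LMX}, which builds on \cite{AKP,Rajala}. There, an optimal plan is selected by a secondary variational problem. If it splits mass, one localises the measure built from the products $\pi_x\times\pi_x$ at a point of its support, and finds two nearby sources which can exchange destinations at no cost, against the selection. Both steps use the linear structure of $\R^N$, and we replace it as follows. The two sources are found on a common level set of the Kantorovich potential, where their geodesics must meet for a topological reason. The plan is selected as a continuity point of a conditional variance, in place of a minimiser of the Euclidean cost. The use of level sets is borrowed from Cavalletti \cite{CavDec}, the topological step is a variant of Moore's triod theorem \cite{Moore}, and selection by continuity points is familiar from Kirchheim's work on differential inclusions \cite{Kirchheim}.

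We will use optimality through \emph{cyclical monotonicity}. A set $\Gamma\subseteq X\times X$ is $c$-cyclically monotone if, for any finitely many pairs $(x_i,y_i)\in\Gamma$, no permutation of the $y_i$ lowers $\sum_i c(x_i,y_i)$. We write $\Gamma_x:=\{y:(x,y)\in\Gamma\}$. The following facts are classical, see \cite[Theorem 5.10]{Villani} and its proof.

\begin{prop}\label{prop:potential}
If $\mathscr C(\mu,\nu)<\infty$, the support of every $\pi\in\OptPlans(\mu,\nu)$ is $c$-cyclically monotone. Every compact $c$-cyclically monotone set $\Gamma$ has a \emph{potential}, namely a function $\varphi:X\to\R$, Lipschitz on bounded sets, such that
\begin{equation}\label{eq:potential}
\varphi(z)-\varphi(x)\leq d(z,y)^p-d(x,y)^p\qquad\text{for all }(x,y)\in\Gamma,\ z\in X.
\end{equation}
\end{prop}

\noindent The Lipschitz bound holds because $\varphi$ is an infimum of functions $d(\cdot,y)^p+\text{const}$, with $y$ in a bounded set. Until Section \ref{sec:L1} we assume that $1<p<\infty$ and that $X$ is geodesic.

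\section{The length of transport geodesics}

In this section we show that mass can only be split between destinations at the same distance from the source. We first specify the admissible first marginals.

\begin{definition}
A \emph{chart} is a bi-Lipschitz map from an open subset of $X$ onto an open subset of $\R^N$. A measure $\mu\in\Prob(X)$ is \emph{$N$-regular} if $\mu\ll\Haus^N$ and $\mu$-almost every point lies in the domain of a chart.
\end{definition}

By separability, countably many charts cover a set of full measure, and in each of them $\mu$ is absolutely continuous with respect to $\Leb^N$. The next statement is a form of the metric Brenier theorem \cite{AGS,AR}. We prove it with the exchange at a density point used in \cite{LMX}.

\begin{prop}\label{prop:length}
Let $\mu$ be $N$-regular and let $\Gamma$ be compact and $c$-cyclically monotone. Then $d(x,\cdot)$ is constant on $\Gamma_x$ for $\mu$-almost every $x$.
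\end{prop}

\begin{proof}
Otherwise, there are $0<a<b$ such that the compact set
\[
A:=\{x:\text{there are }y,y'\in\Gamma_x\text{ with }d(x,y')\leq a,\ d(x,y)\geq b\}
\]
has positive measure. Let $x\in A$ be a Lebesgue density point of $A$ in some chart. Take $y\in\Gamma_x$ with $L:=d(x,y)\geq b$ and a unit speed geodesic $\sigma$ from $x$ to $y$. By density, there are $z_s\in A$ with $d(z_s,\sigma(s))=o(s)$ as $s\downarrow0$. Choose $y_s\in\Gamma_{z_s}$ with $d(z_s,y_s)\leq a$. The triangle inequality and the convexity of $r\mapsto r^p$ give
\begin{align*}
c(z_s,y)+c(x,y_s)-c(x,y)-c(z_s,y_s)&\leq (L-s+o(s))^p-L^p+(a+s+o(s))^p-a^p\\
&=p\,(a^{p-1}-L^{p-1})\,s+o(s).
\end{align*}
This is negative for small $s$, which is impossible in a $c$-cyclically monotone set.
\end{proof}

If $\varphi$ is a potential for $\Gamma$, $(x,y)\in\Gamma$ and $\sigma:[0,L]\to X$ is a unit speed geodesic from $x$ to $y$, then \eqref{eq:potential} yields
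\begin{equation}\label{eq:descent}
\varphi(\sigma(s))-\varphi(x)\leq(L-s)^p-L^p\leq0\qquad\text{for all }s\in[0,L].
\end{equation}

\begin{prop}\label{prop:levels}
Let $\mu$ be $2$-regular, let $\Gamma$ be compact and $c$-cyclically monotone with potential $\varphi$, and set $E:=\{x:\Gamma_x\setminus\{x\}\neq\emptyset\}$. Then:
\begin{itemize}
\item[(i)] for $\mu$-almost every $x\in E$ there is a continuous curve $\eta:[0,1]\to X$ with $\eta(0)=x$ and $\varphi(\eta(s))>\varphi(x)$ for all $s>0$;
\item[(ii)] for every measure $m\leq\mu|_E$, almost all conditional measures of $m$ with respect to $\varphi$ have no atoms.
\end{itemize}
\end{prop}

\begin{proof}
We work in a chart. By Rademacher's theorem $\varphi$ is differentiable at $\mu$-almost every $x\in E$, and $\nabla\varphi(x)\neq0$ by \eqref{eq:descent}. A short segment in the direction of $\nabla\varphi(x)$ proves (i). If $m=\rho\Leb^2$, the coarea formula gives
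\[
m=\int_\R m_a\de a,\qquad m_a:=\frac{\rho}{|\nabla\varphi|}\,\Haus^1|_{\{\varphi=a\}},
\]
and the measures $m_a$ have no atoms. A general $m$ is a countable sum of measures, each concentrated in one chart, so (ii) follows.
\end{proof}

Given a plan $\pi$ with disintegration $(\pi_x)_{x\in X}$ with respect to the first coordinate, we define
\[
\gamma_\pi:=\int_X\delta_x\times\pi_x\times\pi_x\de\mu(x)\in\Prob(X^3).
\]
Points of $X^3$ are called \emph{triples} and written as $\tau=(x,y_1,y_2)$ or $\tau'=(x',y_1',y_2')$. Under $\gamma_\pi$, both $(x,y_1)$ and $(x,y_2)$ have law $\pi$.

\begin{corollary}\label{cor:split}
Let $\mu$ be $N$-regular, let $\mathscr C(\mu,\nu)<\infty$ and suppose that $\pi\in\OptPlans(\mu,\nu)$ is not induced by a map. Then there is a compact $c$-cyclically monotone set $\Gamma$ such that $\gamma_\pi(\Sigma)>0$, where
\[
\Sigma:=\{\tau: y_1,y_2\in\Gamma_x,\ y_1\neq y_2,\ d(x,y_1)=d(x,y_2)>0\}.
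\]
\end{corollary}

\begin{proof}
By assumption $\beta:=\gamma_\pi(\{y_1\neq y_2\})>0$. Take a compact set $\Gamma\subseteq\supp\pi$ with $\pi(\Gamma)>1-\beta/2$ and apply Proposition \ref{prop:length}.
\end{proof}

\section{Locally planar spaces}

We now introduce the only geometric assumption of our main theorem, and derive from it a crossing property.

\begin{definition}
An open set $O\subseteq X$ is \emph{planar} if there is a continuous injective map $\iota:O\to\R^2$. The space $X$ is \emph{locally planar} if it is covered by planar open sets.
\end{definition}

\begin{example}
Every surface, with or without boundary, is locally planar for any distance inducing its topology. So is the closure of a bounded Lipschitz domain in $\R^2$, with the intrinsic distance defined by any norm. In this case every $\mu\ll\Leb^2$ is $2$-regular.
\end{example}

\begin{example}
Without local planarity, $2$-regularity does not give optimal maps. Glue three half-planes along their boundary lines and take a copy of the same square in each. Let $\mu$ be uniform on the first square and $\nu$ uniform on the union of the other two. Folding the third half-plane onto the second sends every optimal plan to the unique Euclidean one, which is a translation. Thus the destination determines the source, and the only optimal plan divides each point into two halves.
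\end{example}

A \emph{tripod} is a family $\ell=(\ell_0,\ell_1,\ell_2)$ of continuous curves $[0,1]\to X$, called \emph{legs}, with a common starting point. We use the following theorem of van Kampen \cite{vK} on the graph $K_{3,3}$, see also \cite[Chapter 5]{Matousek}.

\begin{theorem}\label{thm:vK}
For $k,i\in\{0,1,2\}$, let $e_{ki}$ be a continuous path in $\R^2$ from a point $o_k$ to a point $q_i$. Then $e_{ki}$ meets $e_{lj}$ for some $k\neq l$ and $i\neq j$.
\end{theorem}

\begin{prop}\label{prop:tripods}
Let $\bar\ell$ be a tripod contained in a planar open set, with $\bar\ell_i(1)\notin\bar\ell_j([0,1])$ whenever $i\neq j$. There is $\delta>0$ with the following property. If $\ell^0,\ell^1,\ell^2$ are tripods at uniform distance less than $\delta$ from $\bar\ell$, then $\ell^k_i$ meets $\ell^l_j$ for some $k\neq l$ and $i\neq j$.
\end{prop}

\begin{proof}
Let $\iota:O\to\R^2$ be the injection and put $q_i:=\iota(\bar\ell_i(1))$. Choose pairwise disjoint closed discs $D_i$ centred at $q_i$, such that $D_i$ misses $\iota\circ\bar\ell_j$ for $j\neq i$. If $\delta$ is small, every tripod $\ell$ within $\delta$ of $\bar\ell$ lies in $O$, satisfies $\iota(\ell_i(1))\in D_i$, and is such that $D_i$ misses $\iota\circ\ell_j$ for $j\neq i$.

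Let $e_{ki}$ be the path $\iota\circ\ell_i^k$ followed by a segment in $D_i$ ending at $q_i$. By Theorem \ref{thm:vK}, $e_{ki}$ meets $e_{lj}$ for some $k\neq l$ and $i\neq j$. A common point lies neither in $D_i$ nor in $D_j$, so it belongs to $\iota\circ\ell^k_i$ and to $\iota\circ\ell^l_j$. We conclude by the injectivity of $\iota$.
\end{proof}

\section{The secondary variational problem}

A metric space carries no natural secondary cost, so we measure the splitting of mass directly. By separability, there is a countable family $\mathcal F$ of continuous functions $\chi:X\to[0,1]$ such that, whenever $y_1\neq y_2$, some $\chi\in\mathcal F$ equals $1$ near $y_1$ and $0$ near $y_2$. Assume $\mathscr C(\mu,\nu)<\infty$ and, for $\pi\in\OptPlans(\mu,\nu)$ and $\chi\in\mathcal F$, define
\[
\chi^\pi(x):=\int_X\chi\de\pi_x,\qquad V_\chi(\pi):=\int_X\chi^2\de\nu-\int_X(\chi^\pi)^2\de\mu\geq0 .
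\]
Thus $V_\chi(\pi)$ is the average variance of $\chi$ under $\pi_x$, and it vanishes if $\pi$ is induced by a map. Our secondary problem is to minimise all the $V_\chi$ on $\OptPlans(\mu,\nu)$. The formula
\[
\int_X(\chi^\pi)^2\de\mu=\sup_{\zeta\in C_b(X)}\left\{2\int_{X\times X}\zeta(x)\chi(y)\de\pi-\int_X\zeta^2\de\mu\right\}
\]
shows that $V_\chi$ is upper semicontinuous, which is the wrong direction for the direct method. We therefore select
\[
\Pi_2(\mu,\nu):=\{\pi\in\OptPlans(\mu,\nu): V_\chi\text{ is continuous at }\pi\text{ for all }\chi\in\mathcal F\},
\]
where continuity is relative to $\OptPlans(\mu,\nu)$. A bounded semicontinuous function on a compact metric space is continuous on a dense $G_\delta$ set. By Baire's theorem, $\Pi_2(\mu,\nu)$ is a dense $G_\delta$ subset of $\OptPlans(\mu,\nu)$. It contains every optimal plan induced by a map, since a non-negative upper semicontinuous function is continuous at its zeros.

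\begin{definition}
An ordered pair of triples $(\tau,\tau')$ is \emph{exchangeable} if
\[
c(x,y_1')+c(x',y_2)\leq c(x,y_2)+c(x',y_1').
\]
The closed set of exchangeable pairs is denoted by $R$.
\end{definition}

The next proposition takes the place of the second order monotonicity used in \cite{LMX}. It says that a selected plan admits few exchanges at small distances. We write $|\lambda|$ for the total mass of a measure $\lambda$.

\begin{prop}\label{prop:exchange}
Let $\pi\in\Pi_2(\mu,\nu)$, let $\chi\in\mathcal F$ and let $W$ be a Borel set of triples on which $\chi(y_1)=1$ and $\chi(y_2)=0$. For $n\geq1$, let $\lambda_n$ be a measure on $X^3\times X^3$ which is concentrated on $R\cap\{0<d(x,x')\leq1/n\}$ and whose two marginals are at most $\gamma_\pi|_W$. Then $|\lambda_n|\to0$.
\end{prop}

\begin{proof}
Fix $n$ and choose $\delta>0$ with $\lambda_n(\{d(x,x')>\delta\})\geq|\lambda_n|/2$. Partition $X$ into countably many Borel sets of diameter at most $\delta$, and put each of them in a random set $S$ independently with probability $1/2$. If $d(x,x')>\delta$, the event $\{x\in S,\ x'\notin S\}$ has probability $1/4$. Hence there is a Borel set $S_n$ such that the restriction $\lambda_n'$ of $\lambda_n$ to $\{x\in S_n,\ x'\notin S_n\}$ satisfies $|\lambda_n'|\geq|\lambda_n|/8$. Define
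\[
\pi^n:=\pi+\int\big(\delta_{(x,y_1')}+\delta_{(x',y_2)}-\delta_{(x,y_2)}-\delta_{(x',y_1')}\big)\de\lambda_n'(\tau,\tau').
\]
Each of the two subtracted measures is at most $\pi$. One is concentrated on $S_n\times X$ and the other on its complement, so $\pi^n\geq0$. The marginals are unchanged and, by the definition of $R$, the cost does not increase. Therefore $\pi^n\in\OptPlans(\mu,\nu)$.

Since $d(x,x')\leq1/n$, testing against bounded Lipschitz functions shows that $\pi^n\to\pi$ weakly. It follows that $\chi^{\pi^n}\to\chi^\pi$ weakly in $L^2(\mu)$. The norms converge too, because $V_\chi$ is continuous at $\pi$, so the convergence is strong. Integrating $\mathbf 1_{S_n}(x)\chi(y)$ against $\pi^n-\pi$, we obtain
\[
\frac{|\lambda_n|}{8}\leq|\lambda_n'|=\int\big(\chi(y_1')-\chi(y_2)\big)\de\lambda_n'=\int_{S_n}\big(\chi^{\pi^n}-\chi^\pi\big)\de\mu\longrightarrow0.\qedhere
\]
\end{proof}

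\section{Proof of the main result on surfaces}

\begin{theorem}\label{thm:main}
Let $(X,d)$ be a complete, separable, geodesic and locally planar metric space, and let $c=d^p$ with $1<p<\infty$. Let $\mu,\nu\in\Prob(X)$, with $\mu$ $2$-regular and $\mathscr C(\mu,\nu)<\infty$. Then an optimal plan is induced by a map if and only if it belongs to $\Pi_2(\mu,\nu)$. In particular, optimal transport maps exist, and the plans they induce form a dense $G_\delta$ subset of $\OptPlans(\mu,\nu)$.
\end{theorem}

\begin{proof}
It remains to show that every $\pi\in\Pi_2(\mu,\nu)$ is induced by a map. Suppose that $\pi$ is not. Take $\Gamma$ and $\Sigma$ from Corollary \ref{cor:split}, and let $\varphi$ be a potential for $\Gamma$.

\medskip\noindent\underline{Step 1}: Localisation. A \emph{fork} over $\tau\in\Sigma$ consists of two continuous curves $\sigma_1,\sigma_2:[-1,1]\to X$ and a number $b\in[0,1)$ such that
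\begin{itemize}
\item[(a)] $\sigma_i|_{[0,1]}$ is a constant speed geodesic from $x$ to $y_i$;
\item[(b)] $\sigma_1=\sigma_2$ on $[-1,b]$, and $\sigma_1(s)\neq\sigma_2(s)$ for $s\in(b,1]$;
\item[(c)] $\varphi(\sigma_1(s))>\varphi(x)$ for $s\in[-1,0)$.
\end{itemize}
A fork exists over $\gamma_\pi$-almost every $\tau\in\Sigma$. Indeed, take two geodesics as in (a), let $b$ be the last time at which they agree, and replace the second one by the first on $[0,b]$. Then extend both to $[-1,0]$ using Proposition \ref{prop:levels}(i).

Conditions (a)--(c) are Borel in $(\tau,\sigma_1,\sigma_2,b)$. By the Jankov--von Neumann selection theorem and Lusin's theorem, there is a compact set $W_0\subseteq\Sigma$ with $\gamma_\pi(W_0)>0$ on which we can choose a fork $(\sigma_1^\tau,\sigma_2^\tau,b^\tau)$ depending continuously on $\tau$, for the uniform distance between curves.

Fix $\bar\tau\in\supp(\gamma_\pi|_{W_0})$ and $0<\epsilon<1-b^{\bar\tau}$. For $\tau\in W_0$ near $\bar\tau$, define a tripod $\ell^\tau$ by
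\[
\ell_0^\tau(s):=\sigma_1^\tau(b^\tau-\epsilon s),\qquad\ell_i^\tau(s):=\sigma_i^\tau(b^\tau+\epsilon s)\quad(i=1,2).
\]
We take $\epsilon$ so small that $\ell^{\bar\tau}$ lies in a planar open set. Suppose that, in a fork, $\sigma_i(s)=\sigma_j(s')$ with $s\geq0$. Then $s'\geq0$ by \eqref{eq:descent} and (c), and $s'=s$ because $d(x,y_1)=d(x,y_2)>0$. Together with (b), this shows that the endpoint of each leg of $\ell^{\bar\tau}$ lies on no other leg. Let $\delta$ be given by Proposition \ref{prop:tripods} for this tripod.

We can now choose $\chi\in\mathcal F$ and a compact neighbourhood $W$ of $\bar\tau$ in $W_0$ such that, for all $\tau\in W$, the tripod $\ell^\tau$ is within $\delta$ of $\ell^{\bar\tau}$, $\chi(y_1)=1$ and $\chi(y_2)=0$. By the choice of $\bar\tau$, we have $\gamma_\pi(W)>0$.

\medskip\noindent\underline{Step 2}: We claim that, if $\varphi$ takes the same value $a$ at the first components of $\tau_0,\tau_1,\tau_2\in W$, then $(\tau_k,\tau_l)\in R$ for some $k\neq l$.

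By Proposition \ref{prop:tripods}, two legs $\ell_i^{\tau_k}$ and $\ell_j^{\tau_l}$, with $k\neq l$ and $i\neq j$, have a common point $w$. One of $i,j$ is not $0$, so $\varphi(w)\leq a$ by \eqref{eq:descent}. By (c), in both forks $w$ is reached at a non-negative time. The leg with index $0$ is part of both curves of its fork. Hence we can name the two triples $\tau$ and $\tau'$ in such a way that $w$ lies on a geodesic from $x$ to $y_2$ and on a geodesic from $x'$ to $y_1'$. The triangle inequality through $w$ gives
\[
d(x,y_1')+d(x',y_2)\leq d(x,y_2)+d(x',y_1').
\]
On the other hand, since $\varphi(x)=\varphi(x')$, inequality \eqref{eq:potential} gives
\[
d(x',y_2)\geq d(x,y_2)\qquad\text{and}\qquad d(x,y_1')\geq d(x',y_1').
\]
The last two inequalities are therefore equalities, and $(\tau,\tau')\in R$.

\medskip\noindent\underline{Step 3}: Conclusion. Given $n\geq1$, partition $W$ into finitely many Borel sets $W_1,W_2,\dots$, in each of which the first components are at distance at most $1/n$ from one another. Disintegrate
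\[
\gamma_\pi|_W=\int\gamma_\xi\de q(\xi)
\]
with respect to the map sending $\tau\in W_j$ to $\xi=(j,\varphi(x))$. Here the $\gamma_\xi$ are probability measures and $|q|=\gamma_\pi(W)$. Set
\[
\lambda_n:=\int(\gamma_\xi\times\gamma_\xi)|_R\de q(\xi).
\]
Both marginals of $\lambda_n$ are at most $\gamma_\pi|_W$. By Proposition \ref{prop:levels}(ii), applied to the first marginal of each $\gamma_\pi|_{W_j}$, the law of $x$ under $\gamma_\xi$ has no atoms for $q$-almost every $\xi$. Thus $0<d(x,x')\leq1/n$ holds $\lambda_n$-almost everywhere.

Finally, draw three independent triples with law $\gamma_\xi$. By Step 2, almost surely one of the six ordered pairs they form is in $R$. Hence $(\gamma_\xi\times\gamma_\xi)(R)\geq1/6$, and $|\lambda_n|\geq\gamma_\pi(W)/6$ for every $n$. This contradicts Proposition \ref{prop:exchange}.
\end{proof}

A complete and locally compact length space is geodesic, so we obtain the following consequence.

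\begin{corollary}\label{cor:surfaces}
Let $M$ be a connected smooth surface, possibly with boundary, and let $d$ be a complete length distance on $M$ which induces its topology and is locally bi-Lipschitz to the Euclidean distance in coordinates. Let $1<p<\infty$ and let $\mu,\nu\in\Prob(M)$ have finite $p$-th moments, with $\mu$ absolutely continuous. Then there is an optimal transport map from $\mu$ to $\nu$.
\end{corollary}

\begin{remark}
The corollary applies to complete continuous Riemannian metrics, and to complete continuous fields of norms with no strict convexity. A constant field gives back the existence of optimal maps for all norms on $\R^2$ \cite{CDS,LMX}. Theorem \ref{thm:main} also applies to compact polyhedral surfaces with arbitrary cone angles.
\end{remark}

\section{The regularity threshold in higher dimension}

From now on, $\omega:[0,\infty)\to[0,\infty)$ is continuous, concave and non-decreasing, with $\omega(0)=0$ and the normalisation $\omega(1)=1$. In particular $\omega(r)\geq\min\{r,1\}$. A Riemannian metric is of class $C^{1,\omega}$ if its coefficients in smooth coordinates are $C^1$ and their first derivatives locally have a multiple of $\omega$ as modulus of continuity.

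The sufficiency of \eqref{eq:O} follows from McCann's argument \cite{McCann} and a second order version of Osgood's uniqueness criterion.

\begin{theorem}\label{thm:osgood}
Assume \eqref{eq:O} and let $1<p<\infty$. Let $g$ be a complete $C^{1,\omega}$ metric on a connected manifold without boundary. If $\mu$ is absolutely continuous and $\mathscr C(\mu,\nu)<\infty$, there is exactly one optimal plan, and it is induced by a map.
\end{theorem}

\begin{proof}
Since $g$ is $C^1$, unit speed minimising geodesics are $C^2$ and solve the geodesic equation, by the du Bois-Reymond argument (see \cite{SS}). We first show that they are determined by their initial position and velocity. Let $\sigma,\tilde\sigma$ be two solutions with the same data at $s=0$, and put $a:=|\sigma-\tilde\sigma|$ and $v:=|\sigma'-\tilde\sigma'|$ in coordinates. The Christoffel symbols have a multiple of $\omega$ as modulus of continuity, so $v(s)\leq\kappa_0\int_0^s(\omega(a)+v)$ for small $s\geq0$. Gronwall's lemma gives $v(s)\leq\kappa\int_0^s\omega(a)$ for some constant $\kappa$.

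Define $A$ by $A''=\kappa\,\omega(a)$ and $A(0)=A'(0)=0$. Then $a\leq A$, $A'\geq0$ and $A''\leq\kappa\,\omega(A)$. Multiplying by $A'$ and integrating, we find $A'\leq\sqrt{2\kappa A\,\omega(A)}$. Therefore
\[
\int_0^{A(s)}\frac{\mathrm dr}{\sqrt{r\,\omega(r)}}\leq\sqrt{2\kappa}\,s,
\]
and \eqref{eq:O} forces $A(s)=0$. Thus $\sigma=\tilde\sigma$ for small $s$, and by continuation on their common domain.

Suppose now that an optimal plan is not induced by a map. By Corollary \ref{cor:split} and Rademacher's theorem, there is $\tau\in\Sigma$ such that a potential $\varphi$ of $\Gamma$ is differentiable at $x$. Let $L:=d(x,y_1)=d(x,y_2)$. From \eqref{eq:potential} we get $\varphi(z)-\varphi(x)\leq(L+d(x,z))^p-L^p$, so $|\nabla^g\varphi(x)|_g\leq pL^{p-1}$. By \eqref{eq:descent}, a unit speed geodesic $\sigma_i$ from $x$ to $y_i$ satisfies $g(\nabla^g\varphi(x),\sigma_i'(0))\leq-pL^{p-1}$. The equality case of the Cauchy--Schwarz inequality gives $\sigma_1'(0)=\sigma_2'(0)$, hence $y_1=y_2$, a contradiction.

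So all optimal plans are induced by maps. Uniqueness follows, since the average of two distinct ones would not be.
\end{proof}

\subsection{Gradient flows as geodesics}

To prove that \eqref{eq:O} is necessary, we turn flows of time-dependent gradient fields into families of minimising geodesics. Write $N=n+1$, denote points of $\R^N$ by $(t,x)\in\R\times\R^n$, and let $B_r(z)$ be the open Euclidean ball in $\R^n$, with $B_r:=B_r(0)$. Set
\[
\theta(r):=\sqrt{r/\omega(r)}\qquad(0<r\leq1).
\]
This function is non-decreasing and $\theta(r)\geq r$.

A \emph{profile} is a function $w\in C_c^\infty((0,1)\times B_1)$, and $\Phi_w$ is the time-one map of $x'=\nabla_xw(t,x)$. Take $r\leq1$, finitely many disjoint balls $B_r(z)$ and a profile $w_z$ for each of them. The \emph{block} of radius $r$ on the time interval $(t_0,t_0+h)$ is the function
\[
u(t,x):=\frac{r^2}{h}\sum_z w_z\Big(\frac{t-t_0}{h},\frac{x-z}{r}\Big).
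\]
Over this interval, the flow of $\nabla_xu$ sends $z+r\xi$ to $z+r\Phi_{w_z}(\xi)$, for $\xi\in B_1$.

We always take the duration to be $h=\Lambda\theta(r)$, where $\Lambda\geq1$ is chosen as follows. The functions $P:=\partial_tu$ and $Q:=|\nabla_xu|^2$ are rescalings of $\partial_tw_z$ and $|\nabla_xw_z|^2$, multiplied by $r^2/h^2=r\omega(r)/\Lambda^2$. Each derivative produces a factor $1/h$ or $1/r$, and $h\geq r$. We can therefore fix $\Lambda$, \emph{depending only on $n$ and on the largest $C^3$ norm of the profiles}, so that
\begin{equation}\label{eq:block}
|u|\leq r,\qquad|D^mP|+|D^mQ|\leq\tfrac12\,r^{1-m}\omega(r)\quad(m=0,1,2).
\end{equation}

\begin{prop}\label{prop:metric}
Let $u$ be the sum of a sequence of blocks with pairwise disjoint time intervals and with radii tending to $0$. Then $u\in C^1(\R^N)$ and
\[
g:=(1+\partial_tu+|\nabla_xu|^2)\big((1+\partial_tu)\,\mathrm dt^2+|\mathrm dx|^2\big)
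\]
is a complete metric of class $C^{1,\omega}$. Moreover, the function $U:=t+u$ satisfies $U(b)-U(a)\leq d(a,b)$ for all $a,b\in\R^N$. Equality holds if and only if $a=(t_1,x(t_1))$ and $b=(t_2,x(t_2))$ for some $t_1\leq t_2$ and some solution of
\begin{equation}\label{eq:ode}
x'(t)=\nabla_xu(t,x(t)).
\end{equation}
\end{prop}

\begin{proof}
The blocks have disjoint supports. By \eqref{eq:block}, the series defining $u$, $P=\partial_tu$ and $Q=|\nabla_xu|^2$ converge in $C^1$, and $|P|+|Q|\leq1/2$. Let $F$ be the contribution to $P$ or to $Q$ of a block of radius $r$. By \eqref{eq:block} and the concavity of $\omega$,
\[
|DF(a)-DF(b)|\leq\omega(r)\min\{1,|a-b|/r\}\leq\omega(|a-b|).
\]
At most two blocks contribute at $a$ and $b$, so $DP$ and $DQ$ have modulus of continuity $2\omega$. Hence $g$ is of class $C^{1,\omega}$. It is complete because it is uniformly comparable to the Euclidean metric.

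A direct computation gives
\[
\nabla^gU=\frac{(1,\nabla_xu)}{1+P+Q},\qquad|\nabla^gU|_g=1.
\]
Thus every Lipschitz curve from $a$ to $b$ has length at least $U(b)-U(a)$. For a unit speed curve, equality holds exactly when it is an integral curve of $\nabla^gU$, that is, a reparametrised graph of a solution of \eqref{eq:ode}. Since minimising curves exist, the statement follows.
\end{proof}

The next proposition is the step which is impossible on a surface. By a \emph{homothety} we mean a map $x\mapsto\rho x+v$ with $\rho>0$.

\begin{prop}\label{prop:rearrange}
Let $n\geq2$ and let $C_1,C_1',\dots,C_m,C_m'\subseteq B_1$ be pairwise disjoint closed cubes. For every large integer $k$, there are pairwise disjoint closed balls $\overline B_{2^{-k}}(z_i)\subseteq B_1$ and a profile $w$, such that $\Phi_w$ is a homothety on each cube and $\Phi_w(C_i\cup C_i')\subseteq B_{2^{-k-1}}(z_i)$.
\end{prop}

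\begin{proof}
Fix distinct points $z_i\in B_1$ and take $k$ so large that the closed balls are disjoint and contained in $B_1$. Choose two distinct target points in each $B_{2^{-k-1}}(z_i)$. As $n\geq2$, the open set of ordered $2m$-tuples of distinct points of $B_1$ is connected. So there are smooth paths $\xi_1,\dots,\xi_{2m}:[0,1]\to B_1$, from the centres of the cubes to the corresponding targets, whose values are distinct at each time. We take them constant on $[0,2/3]$ and near $1$. Choose $\delta>0$ such that, for each $t$, the balls $\overline B_{2\delta}(\xi_l(t))$ are disjoint and contained in $B_1$, and such that $B_\delta(\xi_l(1))$ lies in the corresponding $B_{2^{-k-1}}(z_i)$. Set
\[
w(t,x):=-\frac{\lambda(t)}2\sum_l\zeta_l(x)\,|x-\xi_l(0)|^2+\sum_l\zeta(x-\xi_l(t))\,\langle\xi_l'(t),x\rangle .
\]
Here the $\zeta_l\in C_c^\infty(B_1)$ have disjoint supports and $\zeta_l=1$ near the $l$-th cube, $\zeta\in C_c^\infty(B_{2\delta})$ equals $1$ on $B_\delta$, and $\lambda\in C_c^\infty((0,1/2))$ is non-negative. For $t\leq1/2$ the flow shrinks each cube about its centre by the factor $\exp(-\int\lambda)$. If $\int\lambda$ is large, the $l$-th cube ends up in $B_\delta(\xi_l(0))$. For $t\geq1/2$ the flow translates this ball along $\xi_l$.
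\end{proof}

\subsection{The counterexample}

We now concatenate rearrangements at smaller and smaller scales in finite time. This scheme goes back to the examples of Aizenman \cite{Aizenman} and Depauw \cite{Depauw} for rough vector fields. To reach the exact threshold, we contract each configuration before rearranging it, so that the rearrangement takes almost no time.

\begin{theorem}\label{thm:counter}
Let $N\geq3$ and suppose that \eqref{eq:O} fails. There exist a $C^{1,\omega}$ metric on $\R^N$, Euclidean outside a compact set and smooth outside a hyperplane, and compact sets $A,B$ of positive Lebesgue measure, with the following property. Let $\mu$ and $\nu$ be the uniform probability measures on $A$ and $B$. Then, for every $1<p<\infty$, there is exactly one optimal plan, and it is not induced by a map. Moreover, no map attains the value $\mathscr C(\mu,\nu)$, and \eqref{eq:M} has no minimiser.
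\end{theorem}

\begin{proof}
Since $\theta$ is non-decreasing and $\int_0^1\theta(r)\de r/r<\infty$, we have $\sum_{k\geq0}\theta(2^{-k})<\infty$.

Let $K\subseteq\R^n$ be a product of $n$ copies of a Cantor set of positive measure. We write $K=\bigcap_j\bigcup_{C\in\mathcal Q_j}C$, where each $\mathcal Q_j$ is a finite family of disjoint closed cubes, the families are nested, the diameters tend to $0$, and $\mathcal Q_0=\{C_0\}$. After scaling and translating, we can fix $e\in\R^n$ such that $C_0$ and $C_0+e$ are disjoint subsets of $B_{1/2}$. We also fix the profile $w_*:=-\lambda(t)\zeta(x)|x|^2/2$, where $\lambda\geq0$, $\int\lambda=\log2$ and $\zeta=1$ on $B_{1/2}$. It satisfies $\Phi_{w_*}(\xi)=\xi/2$ on $B_{1/2}$. Call $\Lambda_*$ its constant.

\medskip\noindent\underline{Step 1}: A flow which merges $K$ with $K+e$. We place blocks on consecutive time intervals, finitely many at each stage. Let $\Psi_j$ be the flow map up to the end of stage $j$. We require that there be a radius $r_j=2^{-k_j}$ and points $z_C$, for $C\in\mathcal Q_j$, such that
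\begin{itemize}
\item the balls $\overline B_{r_j}(z_C)$ are disjoint, and for $j\geq1$ each lies in the open ball of the parent cube;
\item $\Psi_j$ is a homothety on $C$ and on $C+e$, and maps both cubes into $B_{r_j/2}(z_C)$.
\end{itemize}
For $j=0$ this holds with $\Psi_0=\id$, $k_0=0$ and $z_{C_0}=0$.

Suppose that stage $j$ is complete, and fix $C\in\mathcal Q_j$. The map $(\Psi_j-z_C)/r_j$ sends the pairs $D$, $D+e$, for $D\in\mathcal Q_{j+1}$ with $D\subseteq C$, to pairs of cubes in $B_{1/2}$, all disjoint. Proposition \ref{prop:rearrange} provides a profile $w_C$ for them, and we use the same $k\geq1$ for all $C$. Let $\Lambda_j$ be the constant of these finitely many profiles, and choose $l>k_j$ with $\Lambda_j\theta(2^{-l})\leq2^{-j}$.

Stage $j+1$ starts with the blocks of profile $w_*$, centres $z_C$ and radii $2^{-k_j},\dots,2^{-l+1}$. They shrink $B_{r_j/2}(z_C)$ homothetically onto $B_{2^{-l}/2}(z_C)$. The stage ends with the block of radius $2^{-l}$, centres $z_C$ and profiles $w_C$. Both requirements then hold with $k_{j+1}=l+k$.

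Each dyadic radius is used at most once, so the total duration $t_*$ satisfies
\[
t_*\leq\Lambda_*\sum_{k\geq0}\theta(2^{-k})+\sum_{j\geq0}2^{-j}<\infty .
\]
Translate time so that the construction occupies $[-t_*,0)$, and add the reflected blocks so that the sum $u$ satisfies $u(-t,x)=-u(t,x)$. Then $u$ has compact support and is smooth for $t\neq0$. Let $g$ and $U$ be given by Proposition \ref{prop:metric}.

Let $x\in K$ and let $C\in\mathcal Q_j$ contain $x$. All blocks after stage $j$ are supported in the disjoint balls of that stage. Hence the solutions of \eqref{eq:ode} which start from $x$ and from $x+e$ at time $-t_*$ stay in $B_{r_j}(z_C)$ from the end of stage $j$ until time $0$. As $t\uparrow0$, they converge to the same point $H(x)$. The map $H:K\to\R^n$ is injective, since the closed balls of each stage are disjoint.

\medskip\noindent\underline{Step 2}: The transport problem. Set
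\[
A:=[-t_*-1,-t_*]\times K,\qquad B:=[t_*,t_*+1]\times\big(K\cup(K+e)\big),\qquad L:=2t_*+1 .
\]
On $A\cup B$ we have $U=t$. Equation \eqref{eq:ode} is invariant under $t\mapsto-t$, and its solutions are unique on each side of $t=0$. So $a=(t_1,x_1)\in A$ and $b=(t_2,x_2)\in B$ lie on the graph of one solution exactly when the solutions through them have the same limit at $t=0$. By Step 1 and Proposition \ref{prop:metric},
\[
d(a,b)\geq t_2-t_1,\qquad\text{with equality if and only if }x_2\in\{x_1,x_1+e\}.
\]
Under any $\pi\in\mathsf{Adm}(\mu,\nu)$ the mean of $t_2-t_1$ is $L$, so Jensen's inequality gives
\[
\int d(a,b)^p\de\pi\geq\int(t_2-t_1)^p\de\pi\geq L^p .
\]
Equality holds throughout if and only if $\pi$ is concentrated on the graphs of the two translations $S_0(t,x):=(t+L,x)$ and $S_1(t,x):=(t+L,x+e)$. The sets $S_0(A)$ and $S_1(A)$ partition $B$, so on these graphs $a$ is a function of $b$. Consequently, the only optimal plan is
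\[
\tfrac12(\id,S_0)_\#\mu+\tfrac12(\id,S_1)_\#\mu ,
\]
which is not induced by a map. Finally, the infima in \eqref{eq:M} and \eqref{eq:K} coincide when the cost is continuous and $\mu$ has no atoms \cite{Pratelli}. Hence \eqref{eq:M} has no minimiser.
\end{proof}

\begin{example}
If $\omega(r)$ is a multiple of $r\log^\beta(1/r)$ near $0$, with $\beta\geq0$, then \eqref{eq:O} holds exactly when $\beta\leq2$. For $\beta=3$, the metric of Theorem \ref{thm:counter} is of class $C^{1,\alpha}$ for every $\alpha<1$.
\end{example}

\section{The distance cost}\label{sec:L1}

We conclude by showing that neither Theorem \ref{thm:main} nor Theorem \ref{thm:osgood} extends to $p=1$. Here the obstruction is a set of positive measure which meets each transport ray at most once. This phenomenon is known from Katok's example \cite{Milnor}, and its relevance to the Monge problem from \cite{AKP}.

\begin{theorem}\label{thm:L1}
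Let $N\geq2$ and suppose that $\omega(r)/r\to\infty$ as $r\to0$. There exist a complete $C^{1,\omega}$ metric on $\R^N$ and compactly supported $\mu,\nu\in\Prob(\R^N)$, with $\mu\ll\Leb^N$, such that the optimal plan for the cost $c=d$ is unique and is not induced by a map. As before, \eqref{eq:M} has no minimiser.
\end{theorem}

\begin{proof}
Let $N=2$ first. The assumption says that $\theta(r)\to0$. For $j\geq1$ put $\epsilon_j:=2^{-j}$, and choose a profile $w_j$ such that $\Phi_{w_j}$ maps $[-1+\epsilon_j,1-\epsilon_j]$ into $(1-\epsilon_j,1)$. A strong contraction towards $1-\epsilon_j/2$, built as $w_*$ above, has this property. Set $G_j:=\max_{i\leq j}\exp(\sup|\partial_x^2w_i|)$. By Gronwall's lemma, during a block with profile $w_i$, $i\leq j$, the distance between two solutions of \eqref{eq:ode} changes at most by a factor $G_j$, whatever the radius.

We construct two Cantor sets of positive measure. The set $F\subseteq[0,1]$ is obtained by removing, at step $j$, the open middle part of relative length $\epsilon_j$ from each remaining interval. We call the removed intervals \emph{gaps of order $j$}. The second set is $K=\bigcap_jK_j$, where $K_0=[-1,1]$. To obtain $K_j$, we cut the components of $K_{j-1}$ into equal intervals $[z-r_j,z+r_j]$ and keep from each the closed middle part of relative length $1-\epsilon_j$. We take $r_j$ so small that $2^jG_j^{2^j}r_j\leq1/j$, and that the block with profile $w_j$, radius $r_j$ and these centres $z$ fits in a gap of order $j$. Place one such block in every gap of order $j$, for every $j$, and apply Proposition \ref{prop:metric}.

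Let $I$ be one of the $2^j$ time intervals remaining after step $j$. For $t\in I$, the field $\partial_xu(t,\cdot)$ vanishes on the open set $\R\setminus K_j$. Therefore
\begin{equation}\label{eq:alternative}
\text{on $I$, a solution of \eqref{eq:ode} is either constant or stays in one component of $K_j$.}
\end{equation}
This has two consequences.

First, exactly one solution passes through each point. Existence follows from Peano's theorem. By \eqref{eq:alternative}, the distance between two solutions changes by at most $4r_j$ on each interval $I$. It changes at most by a factor $G_j$ on each of the $2^j-1$ gaps of order at most $j$. So two solutions which agree at one time stay within $4\cdot2^jG_j^{2^j}r_j\leq4/j$ of each other for every $j$, and hence coincide.

Second, the graph of a solution meets $A:=F\times K$ at most once. Indeed, let $t_1<t_2$ be in $F$, with $x(t_1)\in K$, and let $j$ be the least order of a gap between them. Then $t_1$ and $t_2$ lie in the two intervals of step $j$ adjacent to this gap. By \eqref{eq:alternative}, the solution enters the gap in $K_j$. By the choice of $w_j$, it leaves the gap outside $K_j$. Using \eqref{eq:alternative} again, we get $x(t_2)\notin K$.

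For $a\in A$, let $\Psi(a)$ be the value at time $1$ of the solution through $a$. The two facts above show that $\Psi$ is continuous and injective. Let $\mu$ be uniform on $A$, define $S_i(a):=(i,\Psi(a))$ for $i=2,3$, and set
\[
\pi_0:=\tfrac12(\id,S_2)_\#\mu+\tfrac12(\id,S_3)_\#\mu .
\]
Let $\nu$ be the second marginal of $\pi_0$. By Proposition \ref{prop:metric}, every admissible plan has cost at least $\int U\de\nu-\int U\de\mu$, and $\pi_0$ attains this bound. Hence every optimal plan is concentrated on pairs $(a,b)$ lying on the graph of one solution. For such pairs, $a\in A$ is determined by $b$. Thus $\pi_0$ is the only optimal plan.

For $N>2$, take the Riemannian product with $\R^{N-2}$ and multiply both marginals by the uniform measure on $[0,1]^{N-2}$. The function $U$ still has unit gradient and the new coordinates are constant along its gradient lines, so the same argument applies.
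\end{proof}

\begin{remark}
The assumption on $\omega$ fails only when $C^{1,\omega}=C^{1,1}$. A $C^{1,1}$ metric on a closed manifold is, by mollification, a uniform limit of smooth metrics with uniformly bounded curvature, and so it defines a finite dimensional $\mathsf{RCD}$ space. In such spaces the Monge problem for the cost $d$ has a solution whenever $\mu$ is absolutely continuous \cite{CavMonge}. On the other hand, the planar metric of Theorem \ref{thm:L1} is Euclidean outside a compact set, so the example can be placed in a large flat torus. On closed manifolds, $C^{1,1}$ is therefore the exact threshold for $p=1$ among the classes $C^{1,\omega}$.
\end{remark}

\end{document}
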